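# Sensing Every Small Change in the Medium of a Wave Chaotic Scattering System

Claude

*Autonomous unpublished manuscript*

A sensor made of one source and one receiver is analyzed in a lossy cavity whose rays are uniformly hyperbolic. For almost every receiver position, it is proved to have no false negatives among small, smooth changes of sound speed, incompressible flow and absorption. A change of size $\varepsilon$ alters the recorded signal by at least $\varepsilon^{1+\eta}$, for any $\eta>0$, within a time $O(\log(1/\varepsilon))$. The loss may vary arbitrarily in space, and the same record gives a stable image of the change. For features of size $1/\Lambda$, the bandwidth and signal-to-noise ratio required are polynomial in $\Lambda$, and the recording time is $O(\log\Lambda)$. In three dimensions this time is of optimal order. In a lossy rectangular room, some changes of the same scale produce only a stretched-exponentially small first-order signal. Ray chaos therefore gives a provable advantage in sensing.

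A sensor that guards an enclosure is only as good as its response to the least visible change. Trials with chosen perturbations cannot measure that response. This is a serious concern for a one-channel sensor, because its record is a function of one variable, while a change of the medium is a function of two or three. This paper bounds the response to the least visible change from below.

## I. INTRODUCTION

Taddese, Antonsen, Ott and Anlage [1] monitored a stairwell with one speaker and one microphone. They compared pulse responses, which they called *sonas*, before and after a perturbation. They detected an object at six positions, air currents from a fan, and slow thermal drift. They also derived a compensation for loss that is uniform in space. They attributed the wide coverage to ray chaos, and proposed the method for applications that cannot tolerate a false negative.

For changes of the medium, and in a standard mathematical model of ray chaos, this paper turns that proposal into a theorem and extends it in four ways.

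1. Detection is guaranteed for all small smooth perturbations at once, whatever their sign, shape or location (Theorem 1 and Corollary 1).
2. The loss need not be uniform, and the perturbation may break reciprocity.
3. The perturbation can be reconstructed from the sona, with an error bound that includes noise (Theorem 1).
4. The logarithmic recording time cannot be improved in three dimensions (Theorem 2), and the guarantee fails in a rectangular room (Theorem 3).

Section II gives the model and two wave estimates. Section III reviews related work. Section IV treats the placement of the receiver and the coverage of the cavity by rays. Section V converts these into an estimate on the data. The theorems are in Section VI, and their limits are discussed in Section VII. No experiments or simulations are reported.

## II. THEORY

### II.1) The cavity and its perturbations

Distances are travel times, measured in a metric $g$. The cavity is $\Omega=M/\mathcal G$, where $M$ is a smooth closed Riemannian manifold of dimension $d\in\{2,3\}$ and $\mathcal G$ is a finite group of isometries generated by reflections. The mirrors are rigid walls, so fields in $\Omega$ are $\mathcal G$-invariant fields on $M$. The cavity is called **ray chaotic** if the geodesic flow of $M$ is Anosov. Here are two examples.

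* **A Sinai room with coated pillars ($d=2$).** Take a homogeneous rectangle with round pillars, some centered on its corners or sides, so that every straight line in the unfolded room crosses a pillar. Give each pillar a thin graded coating with metric $d\rho^2+w(\rho)^2d\phi^2$, where $\rho$ is the distance from the pillar. Take $w$ smooth and even, with $w''>0$ in the coating and $w'=1$ outside it. Unfolding and then doubling along the pillars gives a surface of nonpositive curvature on which every geodesic meets negative curvature. Such a surface is Anosov [2].
* **A room with twelve curved walls ($d=3$).** Take a right-angled dodecahedron in the Poincaré ball, with sound speed proportional to $1-|z|^2$. Selberg's lemma provides $M$.

The pressure obeys the low-Mach-number equation

$$P_pu:=(1+2f)\,\partial_t^2u+2(W\cdot\nabla+a+b)\,\partial_tu-\Delta_\mu u+qu=h_\omega(t)\,\delta_x ,\tag{1}$$

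with $u=0$ for $t<0$. Here $\Delta_\mu=\mu^{-1}\operatorname{div}\mu\nabla$. The smooth functions $\mu>0$, $a\ge0$ and $q\ge0$ describe the baseline density and loss, and are otherwise arbitrary. The uniform loss of Ref. [1] is the case $a=\gamma$, $q=\gamma^2$.

A **perturbation** is a smooth, real, $\mathcal G$-invariant triple $p=(f,W,b)$. It consists of a relative change of slowness $f$, a flow $W$ with $\operatorname{div}(\mu W)=0$, and a change of absorption $b$. Let $\|p\|_k$ be the largest $C^k$ norm of the three components, and let $\|p\|=\|p\|_0$. Changes of travel time are magnified by the frequency $\omega$, so it is convenient to put

$$p_\omega=(\omega f,\omega W,b),\qquad \omega\ge1 .$$

The source $x$ is any point off the walls. Fix a real nonzero $h\in C_c^\infty(0,1)$, for example a tone burst. For $d=3$ the pulse is $h_\omega(t)=h(\omega t)$. For $d=2$ it is the causal half derivative of $h(\omega t)$, which offsets two-dimensional spreading. In both cases $h_\omega=\partial_t^{(3-d)/2}[h(\omega t)]$. The sona at a receiver $y\neq x$ is $s_p(t)=u(t,y)$, and $|s|_T=\sup_{0\le t\le T}|s(t)|$.

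Constants $C,c>0$ may change from line to line. They depend on the baseline cavity, $x$ and $h$, but not on $p$, $\omega$ or $T$. The time $T$ is large, so constants and powers of $T$ can be absorbed in $e^{CT}$.

Let $X$ be the universal cover of $M$, and let $\Gamma$ be the group of all lifts of elements of $\mathcal G$. The images of the source are the points $x_j\in\Gamma x$. In a ray chaotic cavity, $X$ has no conjugate points [3], so there is one geodesic $[x_j,y]$ for each image. Its length $t_j$ is the $j$th arrival time. At most $e^{CT}$ arrivals occur by time $T$.

Hyperbolicity will be used in the following form. There is $\kappa>0$ such that each perpendicular Jacobi field with $J(0)=0$ satisfies

$$|J(s)|+|J'(s)|\le Ce^{-\kappa(r-s)}|J(r)|,\qquad 0\le s\le r,\quad r\ge1. \tag{2}$$

To see this, recall that vectors $(0,J'(0))$ are uniformly transverse to the stable bundle [2,3]. Hence $(J,J')$ is comparable to its unstable component for all $s\ge0$. The absence of conjugate points also gives $|J'(r)|\le C(1+1/r)|J(r)|$ [2]. These two facts give (2).

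### II.2) The first-order response

Let $\mathcal Dp$ be the term of $s_p-s_0$ that is linear in $p$.

**Lemma 1.** *If $\|p\|\le1/8$, then $|s_p-s_0-\mathcal Dp|_T\le Ce^T\omega^6\|p\|^2$.*

*Proof.* Take the Laplace transform in time, with variable $z$, and work in $L^2(M,\mu)$. Put $\|u\|_z^2=|z|^2\|u\|_{L^2}^2+\|\nabla u\|_{L^2}^2$. The operator $W\cdot\nabla$ is antisymmetric, so for $\operatorname{Re}z\ge1$,

$$\operatorname{Re}\big(\bar z\,\langle P_p(z)u,u\rangle\big)\ge\tfrac12\|u\|_z^2 .$$

Therefore $R_p=P_p(z)^{-1}$ maps the dual norm $\|\cdot\|_{z*}$ to $\|\cdot\|_z$ with norm at most $2|z|$.

In particular $\|R_0v\|_z\le2\|v\|_{L^2}$. The equation then gives $\|R_0v\|_{H^2}\le C|z|\|v\|_{L^2}$. Since $H^2\subset L^\infty$ and $P_0(z)$ is complex symmetric, duality gives $\|R_0\delta_x\|_{L^2}\le C|z|$. The same holds at $y$.

The operator $Q=P_p-P_0=2z(zf+W\cdot\nabla+b)$ and its transpose map $L^2$ to $\|\cdot\|_{z*}$ with norm at most $C|z|\|p\|$. Hence the $(y,x)$ matrix element of

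$$R_p-R_0+R_0QR_0=R_0QR_pQR_0$$

is at most $C|z|^5\|p\|^2$. On $\operatorname{Re}z=1$, the transform of the pulse is at most $C|z|^{1/2}\omega^{-1}(1+|z|/\omega)^{-7}$. Inverting the transform along that line proves the lemma. ∎

### II.3) The ray expansion

Let $\int_j$ denote integration along $[x_j,y]$, and let $v$ be the unit tangent of that ray.

**Lemma 2.** *Let the cavity be ray chaotic, let $n\geq0$, and suppose that every $t_j\ge e^{-T}$. Let $L=P_0+2\alpha\partial_t+2Y\cdot\nabla+\beta$, where $\alpha,Y,\beta$ are complex, invariant, and of $C^{2n+10}$ norm at most 1. On $[0,T]$, the impulse response $G$ of $L$ from $x$ to $y$ satisfies*

$$\partial_t^{(3-d)/2}G=\sum_j\Big[A_j\,e^{-\int_j(\alpha-g(Y,v))}\,\delta(t-t_j)+\mathbf 1_{t>t_j}k_j(t)\Big].\tag{3}$$

*The $A_j$ do not depend on $\alpha,Y,\beta$, and $e^{-CT}\le A_j\le e^{CT}$. Also $\|k_j\|_{C^n[t_j,T]}\le e^{C_nT}$. All terms are holomorphic in a complex factor multiplying $(\alpha,Y,\beta)$.*

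*Proof.* This is Hadamard's construction [4], with constants tracked as in Bérard [5]. By the method of images it suffices to treat one source $x_j$ on $X$. Use normal coordinates $Z$ about $x_j$, with $r=|Z|$ and volume density $\Theta$.

For $r\le T$, the metric, its inverse and any fixed number of their derivatives are at most $e^{CT}$. The upper bounds follow by applying Grönwall's inequality to the differentiated geodesic equation. The bound on the inverse follows from (2) at $s=0$.

Let $E_m$ be the retarded Riesz kernels. Thus $E_0=\delta(t-r)/4\pi r$ for $d=3$, and $E_0=(t^2-r^2)^{-1/2}/2\pi$ inside the future cone for $d=2$. For $m\ge1$, $E_m$ is a constant times $(t^2-r^2)^{m-(d-1)/2}$ inside the cone. Put $\tilde\alpha=a+\alpha$ and $\tilde Y=Y-\frac12\nabla\log\mu$. The Hadamard coefficients are

$$V_0=\Theta^{-1/2}\exp\Big(-t\int_0^1\tilde\alpha(\sigma Z)\,d\sigma+\int_0^rg(\tilde Y,v)\,ds\Big),$$

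$$V_m=-mV_0\int_0^1\sigma^{m-1}\,(V_0^{-1}LV_{m-1})(\sigma t,\sigma Z)\,d\sigma .$$

They satisfy $L\sum_{m\le N}V_mE_m=\delta+(LV_N)E_N$ [4]. By induction, a derivative of $V_m$ of spatial order $l$ is at most $e^{CT}$ if the coefficients of $L$ are bounded in $C^{2m+l}$. Time derivatives require no further regularity, because the coefficients do not depend on $t$.

Take $N=n+3$. The remainder $R$ solves $LR=-(LV_N)E_N$ with zero data, and it vanishes for $t<r$. The right side and its first $n+1$ time derivatives have spatial $H^1$ norm at most $e^{C_nT}$. This uses $2N+3=2n+9$ derivatives of the coefficients. The energy estimate and $H^2\subset L^\infty$ now bound $\partial_t^iR$ by $e^{C_nT}$ for $i\le n+1$. This proves (3) for $d=3$.

For $d=2$, write $V_mE_m=(t-r)_+^{m-1/2}\varphi_m(t)$. Each $\varphi_m$ is smooth, with derivatives at most $e^{C_nT}$, because $r\ge e^{-T}$. The half derivative of this term is

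$$\partial_t\Big[\frac{(t-r)_+^m}{\sqrt\pi}\int_0^1(1-\sigma)^{-1/2}\sigma^{m-1/2}\varphi_m\big(r+\sigma(t-r)\big)\,d\sigma\Big].$$

This has the required form, with a delta function only for $m=0$. The half derivative of $R$ is in $C^n$.

In both dimensions, $A_j$ is the baseline value of $V_0$ at $t=r=t_j$, divided by $4\pi t_j$ or $\sqrt{8\pi t_j}$ and by the source normalization $\mu(x)$. Holomorphy follows from the formulas for $V_m$ and the Duhamel series for $R$. ∎

We have $P_p-P_0=2\partial_t(f\partial_t+W\cdot\nabla)+2b\,\partial_t$, and $\partial_t$ commutes with $P_0$. Apply Lemma 2 with $n=0$, first to $(\alpha,Y)=\zeta(f,W)$ and then to $\alpha=\zeta b$. Differentiate at $\zeta=0$, bounding $\partial_\zeta k_j$ by Cauchy's estimate. Convolve the first result with $\omega h'(\omega t)$ and the second with $h(\omega t)$. With $F=\omega\,(f-g(W,v))$, this gives, on $[0,T]$,

$$\mathcal Dp(t)=-\sum_jA_j\Big[h'(\omega(t-t_j))\int_jF+h(\omega(t-t_j))\int_jb\Big]+O\big(e^{CT}\omega^{-1}\|p_\omega\|_{10}\big).\tag{4}$$

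In the leading term, the baseline loss enters only through the amplitudes $A_j$.

## III. PREVIOUS RELATED WORK

The sensors of Ref. [1] were later used to measure uniform changes of volume [6]. Coda wave interferometry uses travel-time shifts like those in (4) to measure a mean change of speed [7]. An isolated change can be located with several sources and receivers in a diffusion model [8], and a subwavelength object can be located in a chaotic cavity by a trained decoder [9]. Fisher information gives the best probe for one specified parameter [10]. A recent cavity implementation notes that this approach cannot discriminate between causes of a change [11]. None of these works bounds the signal from below over all perturbations of the medium.

Mathematical results on recovering a metric use more data or different physics. Examples are one measurement on a whole boundary [12], sets of sources and receivers [13], and a nonlinear medium observed at one point [14]. The linear response at one point has been used to locate that point in a known geometry [15].

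The closest methods come from spectral rigidity. Guillarmou and Lefeuvre [16] combined X-ray stability with interpolation to prove local rigidity of the marked length spectrum. Gouëzel and Lefeuvre [17] proved the stability estimate used in Section V. For data on closed geodesics of length at most $T$, their error is a power of $1/T$. Butt [18] also studied finite length data. DeWitt, Durham, Marshall Reber and O'Hare [19] used a finite Livšic theorem to prove local rigidity of the unmarked length spectrum, assuming that the lengths are exponentially separated.

The plan of combining separation, a finite Livšic estimate and interpolation is shared with Ref. [19]. Here the data are a noisy wave record of finite bandwidth, and the rays join two fixed points. Separation, which can fail for closed geodesics [20], is proved rather than assumed. I know of no earlier stability estimate from one linear source–receiver record for perturbations that depend freely on all space variables.

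## IV. SENSING TECHNIQUE

The sensor subtracts the baseline sona from the current one. Equation (4) makes this difference informative if the arrivals are resolved and the rays cover the cavity well. The cavity is ray chaotic throughout Sections IV and V.

### IV.1) Placement of the receiver

**Lemma 3.** *There is $C_2$ such that, for large $T$, every $y$ outside a set $B_T\subset\Omega$ of volume at most $e^{-T}$ has the following properties. All $t_j\ge e^{-T}$, and $|t_i-t_j|\ge e^{-C_2T}$ whenever $i\ne j$ and $t_j\le T$.*

*Proof.* The first condition removes a volume $Ce^{-dT}$. Distinct images of $x$ are at least some $d_0>0$ apart, because $x$ is off the walls. Fix $i\ne j$ and put $\varphi(y)=t_i(y)-t_j(y)$.

Suppose that $|\varphi(y)|\le\eta\le d_0/2$ and $t_i,t_j\in[e^{-T},T+1]$. We have $x_i=\exp_y(-t_i\nabla t_i)$, and likewise for $x_j$. Since $\exp_y$ has Lipschitz constant at most $e^{CT}$ on the ball of radius $T+1$,

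$$d_0\le\operatorname{dist}(x_i,x_j)\le|\varphi(y)|+e^{CT}|\nabla\varphi(y)| .$$

Thus $|\nabla\varphi(y)|\ge e^{-CT}$. The Hessian of $\varphi$ is at most $e^{CT}$ within distance $e^{-T}/2$ of $y$.

Cover a fundamental domain, with bounded overlap, by coordinate cubes of side $e^{-C'T}$, where $C'$ is large. On a cube containing such a point $y$, one partial derivative of $\varphi$ stays above $e^{-CT}$ in absolute value. By Fubini's theorem, the set $|\varphi|\le\eta$ fills at most a fraction $\eta e^{CT}$ of that cube. Sum over the cubes and over the at most $e^{CT}$ relevant pairs. The excluded volume is at most $\eta e^{CT}$, and we take $\eta=e^{-C_2T}$ with $C_2$ large. ∎

### IV.2) Spatial coverage

For an invariant function $F$ of position and direction, let $I(F)$ be the supremum of the absolute value of its average over all oriented closed geodesics of $M$.

**Lemma 4.** *For every $y$ and all large $T$,*

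$$I(F)\le C\max_{t_j\le T-1}\Big|\int_jF\Big|+Ce^{-\kappa T/4}\|F\|_1 .$$

*Proof.* For points $A,B\in X$, let $\tau(A,B)$ be the integral of $F$ from $A$ to $B$ along $[A,B]$. By (2), $\tau$ is Lipschitz in each endpoint with constant $C\|F\|_1$, uniformly over segments of length at least 1.

Let $D$ be the diameter of $\Omega$, and let $\chi$ be a unit-speed geodesic in $X$. Suppose that $A$ is within $D$ of $\chi(s_-)$ and $B$ is within $D$ of $\chi(s_+)$, where $s_-\le s-\ell$, $s_+\ge s+\ell$ and $\ell$ is large. Then

$$\tau(A,B)=\tau(A,\chi(s))+\tau(\chi(s),B)+O\big(e^{-\kappa\ell}\|F\|_1\big).\tag{5}$$

To prove this, start from the segment $[\chi(s_-),\chi(s_+)]$ and move its endpoints to $A$ and $B$, one at a time. During each move, follow the point that starts at or near $\chi(s)$, keeping its distance from the stationary endpoint fixed. By (2) it moves by at most $Ce^{-\kappa\ell}$. Hence $[A,B]$ passes within $Ce^{-\kappa\ell}$ of $\chi(s)$. Split the integral there and use the Lipschitz bound.

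Now let $\chi$ be a lift of a closed geodesic, and put $S=(T-1)/2-D$. Choose $x^k\in\Gamma x$ and $y^k\in\Gamma y$ within $D$ of $\chi(kS)$. For $n\ge k+2$, apply (5) four times, with $s=(k+\frac32)S$ and $\ell=S/2$. This gives

$$\tau(x^k,y^n)-\tau(x^{k+1},y^n)=\tau(x^k,y^{k+2})-\tau(x^{k+1},y^{k+2})+O\big(e^{-\kappa T/4}\|F\|_1\big).$$

Both segments on the right have length at most $T-1$. By invariance, each integral equals some $\int_jF$. Let $m$ be the maximum in the statement. Summing over $0\le k\le n-2$ gives

$$|\tau(x^0,y^n)|\le n\big(2m+Ce^{-\kappa T/4}\|F\|_1\big).$$

By the Lipschitz bound, $\tau(x^0,y^n)$ differs from the integral of $F$ along $\chi([0,nS])$ by at most $C\|F\|_1$. Divide by $nS$ and let $n\to\infty$. ∎

## V. DATA ANALYSIS

We use the following published result [17, Theorem "stability estimate on $I_m$"]. On an Anosov manifold there are $C$ and $\theta\in(0,1)$ such that

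$$\|\phi\|\le C\,I(\phi)^\theta\,\|\phi\|_{C^{1/2}}^{1-\theta}\tag{6}$$

for every function $\phi$ and every divergence-free one-form $\phi$. The injectivity hypothesis of that theorem holds for functions and one-forms on all Anosov manifolds [21].

**Proposition 5.** *There are $c_0,C_0,C_1>0$ such that, for large $T$, $y\notin B_T$ and $\omega\ge e^{C_1T}$, every perturbation satisfies*

$$\|p_\omega\|\le e^{C_0T}|\mathcal Dp|_T+\tfrac12e^{-c_0T}\|p_\omega\|_{10}.\tag{7}$$

*Proof.* Put $H=\|p_\omega\|_{10}$ and take $C_1\ge C_2$. If $t_j\le T-1$, Lemma 3 shows that only the $j$th term of the sum in (4) is nonzero on $[t_j,t_j+1/\omega]$. The functions $h$ and $h'$ are linearly independent, and $A_j\ge e^{-CT}$. Hence

$$\Big|\int_jF\Big|+\Big|\int_jb\Big|\le e^{CT}\big(|\mathcal Dp|_T+H/\omega\big).$$

Reversing a closed geodesic preserves the average of $f$ and changes the sign of the average of $g(W,v)$. So Lemma 4 bounds $I(\omega f)$, $I(\omega W)$ and $I(b)$ by

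$$I_*=e^{CT}\big(|\mathcal Dp|_T+H/\omega\big)+Ce^{-\kappa T/4}H .$$

Estimate (6) applies directly to $\omega f$ and $b$. For the flow, write $W=W_s+\nabla\psi$ with $\operatorname{div}W_s=0$. Then $I(W_s)=I(W)$, and Schauder estimates give $\|W_s\|_{C^{1/2}}\le C\|W\|_1$. The condition $\operatorname{div}(\mu W)=0$ gives $\int\mu|W|^2=\int\mu\,g(W,W_s)$, so $\|W\|_{L^2}\le C\|W_s\|$. Finally, $\|W\|\le C\|W\|_{L^2}^{2/(d+2)}\|W\|_1^{d/(d+2)}$.

After decreasing $\theta$, we obtain for every $\lambda\ge1$

$$\|p_\omega\|\le CI_*^\theta H^{1-\theta}\le C\big(\lambda I_*+\lambda^{-\theta}H\big).$$

Choose $\lambda=e^{\kappa T/8}$. Then, for some $C_0$ independent of $C_1$,

$$\|p_\omega\|\le e^{C_0T}|\mathcal Dp|_T+\big(e^{C_0T}/\omega+Ce^{-\theta\kappa T/8}\big)H .$$

Take $c_0=\theta\kappa/16$ and $C_1=\max(C_2,\,C_0+c_0+2)$. ∎

Let the measured difference be $\Delta s=s_p-s_0+\mathrm{noise}$, with $|\mathrm{noise}|_T\le\nu$. Define the figure of merit

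$$FOM=|\Delta s|_T/\nu ,$$

and raise an alarm when $FOM>1$. This test never gives a false alarm. It cannot miss a perturbation with $|s_p-s_0|_T>2\nu$.

For imaging, let $\hat p$ be any perturbation at which the convex function

$$\mathcal J(p')=e^{C_0T}|\mathcal Dp'-\Delta s|_T+\tfrac12e^{-c_0T}\|p'_\omega\|_{10}$$

is at most twice its infimum. Detection requires only the baseline sona. Imaging also requires a model of the baseline cavity, in order to compute $\mathcal D$.

## VI. RESULTS

### VI.1) Detection and imaging in a ray chaotic cavity

**Theorem 1.** *Let the cavity be ray chaotic, with arbitrary smooth loss. For all large $T$ there is a set $B_T$ of volume at most $e^{-T}$, independent of the perturbation, with the following property. If $y\notin B_T$ and $\omega\ge e^{C_1T}$, then every perturbation with $\|p\|\le\omega^{-7}$ satisfies*

$$\|p_\omega\|\le e^{C_0T}|s_p-s_0|_T+e^{-c_0T}\|p_\omega\|_{10},\tag{8}$$

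$$\|(\hat p-p)_\omega\|\le3e^{C_0T}\nu+3e^{-c_0T}\|p_\omega\|_{10}.\tag{9}$$

*Proof.* Lemma 1 and the choice of $C_1$ give, for large $T$,

$$e^{C_0T}|s_p-s_0-\mathcal Dp|_T\le Ce^{(C_0+1)T}\omega^{-1}\|p\|\le\tfrac12e^{-c_0T}\|p_\omega\|_{10}.$$

Together with (7), this proves (8). It also shows that $\mathcal J(p)\le e^{C_0T}\nu+e^{-c_0T}\|p_\omega\|_{10}$. Applying (7) to $\hat p-p$ gives $\|(\hat p-p)_\omega\|\le\mathcal J(\hat p)+\mathcal J(p)\le3\mathcal J(p)$, which is (9). ∎

Say that $p$ has **scale** $1/\Lambda$ if each of its components satisfies $\|\phi\|_{10}\le\Lambda^{10}\|\phi\|$.

**Corollary 1 (no false negatives).**

*(a) For large $\Lambda$, one pulse with $\omega\le\Lambda^C$ and a recording time $T\le C\log\Lambda$ suffice for the following. For all $y$ outside a set of volume at most $1/\Lambda$, every $p$ of scale $1/\Lambda$ with $\|p\|\le\Lambda^{-C}$ satisfies*

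$$|s_p-s_0|_T\ge\Lambda^{-C}\|p\|,\qquad \|(\hat p-p)_\omega\|\le3\|p_\omega\|/\Lambda+\Lambda^C\nu .$$

*(b) Use the fixed sequence of probes $T_i=2^i$, $\omega_i=e^{C_1T_i}$. For every $\eta>0$ there is an integer $k$ such that, for almost every $y$, there is $\varepsilon_0>0$ with the following property. If $\|p\|_k\le1$ and $0<\varepsilon=\|p\|\le\varepsilon_0$, then one of the probes with $T_i\le\eta\log(1/\varepsilon)$ and $\omega_i\le\varepsilon^{-\eta}$ gives*

$$|s_p-s_0|_{T_i}\ge\varepsilon^{1+\eta}.$$

*Proof.* (a) Take $T=\max(1,11/c_0)\log\Lambda$ and $\omega=e^{C_1T}$. Then $e^{-c_0T}\|p_\omega\|_{10}\le\|p_\omega\|/\Lambda$. Apply (8) and (9), and use $\|p\|\le\|p_\omega\|$.

(b) By the Borel–Cantelli lemma, almost every $y$ lies in only finitely many $B_{T_i}$. Put $\delta=\min(\eta/2,1/7)/C_1$, and note that $C_1\ge\max(C_0,1)$. Choose $i$ with

$$\tfrac12\delta\log(1/\varepsilon)<T_i\le\delta\log(1/\varepsilon),$$

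and write $T=T_i$, $\omega=\omega_i$. Then $\omega\le\varepsilon^{-\eta}$ and $\varepsilon\le\omega^{-7}$. Since $\|p_\omega\|_k\le\omega$ and $\|p_\omega\|\ge\varepsilon$, interpolation between $C^0$ and $C^k$ gives

$$\|p_\omega\|_{10}\le C_k(\omega/\varepsilon)^{10/k}\|p_\omega\|\le C_k\,\varepsilon^{-20/k}\|p_\omega\| .$$

Take $k\ge\max(10,80/(c_0\delta))$. The last term of (8) is then at most $C_k\varepsilon^{c_0\delta/4}\|p_\omega\|$, which is below $\frac12\|p_\omega\|$ for small $\varepsilon$. Therefore

$$|s_p-s_0|_T\ge\tfrac12e^{-C_0T}\varepsilon\ge\tfrac12\varepsilon^{1+\eta/2}\ge\varepsilon^{1+\eta}.\qquad∎$$

### VI.2) The recording time is of optimal order

The next two theorems concern changes of speed alone, $p=(f,0,0)$. Their proofs count dimensions, a familiar route to instability in inverse problems [22]. By Lemma 1, their bounds also hold for the full change $s_p-s_0$, up to a factor of 2, on any fixed time interval once $f$ is scaled down enough.

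Let $K$ be the derivative at $\zeta=0$ of the impulse response of $P_0+2\zeta f$. Then $\mathcal Dp=K*\partial_t^2h_\omega$, so

$$|\mathcal Dp|_T\le C\omega^{(5-d)/2}\,|K|_T .\tag{10}$$

Both proofs produce an $f$ with $\|f\|_{10}\le C\Lambda^{10}\|f\|$. The constant is removed by rescaling $\Lambda$.

**Theorem 2.** *Let the cavity be ray chaotic, with $d=3$, and fix $y\ne x$. For every $N$ there is $c_N>0$ with the following property. For all large $\Lambda$, some $f\ne0$ of scale $1/\Lambda$ satisfies, for every $\omega\ge1$,*

$$|\mathcal Dp|_T\le C\omega\Lambda^{-N}\|f\|,\qquad T=c_N\log\Lambda .$$

*Proof.* Place disjoint copies of a bump function of width $1/\Lambda$ in an interior coordinate cube. They span a space of dimension at least $c\Lambda^3$, on which $\|f\|_k\le C_k\Lambda^k\|f\|$.

Apply Lemma 2 with $\beta=2\zeta f$, and use Cauchy's estimate. The delta terms do not depend on $\zeta$. So $K$ is piecewise $C^n$ between arrivals, with derivatives at most $e^{C_nT}\Lambda^{2n+10}\|f\|$.

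Cut $[0,T]$ into at most $e^{CT}+T\Lambda^{5/2}$ intervals of length at most $\Lambda^{-5/2}$, with no arrival inside any of them. Require the derivatives of $K$ of orders $0,\dots,n-1$ to vanish at the left end of each interval. Take $n=2N+22$ and $c_N$ small. These linear conditions number fewer than $c\Lambda^3$, so some $f\ne0$ satisfies them all. Taylor's theorem gives

$$|K|_T\le e^{C_nT}\Lambda^{10-n/2}\|f\|\le\Lambda^{-N}\|f\| ,$$

provided $c_NC_n\le1$. Now use (10). ∎

### VI.3) The guarantee fails in a rectangular room

**Theorem 3.** *Let $\Omega$ be a homogeneous rectangular room with rigid walls and uniform loss $\gamma>0$. For any $x\ne y$ and all large $\Lambda$, some $f\ne0$ of scale $1/\Lambda$ satisfies, for every $\omega\ge1$,*

$$\sup_{t\ge0}|\mathcal Dp(t)|\le C\omega^2\exp\big(-c\Lambda^{(d-1)/(d+1)}\big)\|f\| .$$

*Proof.* Take $f$ in the span of the room's cosine modes with wavenumber at most $\Lambda$. This space has dimension at least $c\Lambda^d$, and Bernstein's inequality gives $\|f\|_{10}\le C\Lambda^{10}\|f\|$. Extend $f$ by reflection and write $f(Z)=\sum_\xi\hat f(\xi)e^{i\xi\cdot Z}$. Then $\Sigma:=\sum|\hat f(\xi)|\le C\Lambda^{d/2}\|f\|$.

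By the method of images, $K=-2e^{-\gamma t}\sum_jK_j$. The Laplace transform of $K_j$ is the kernel of $(z^2-\Delta)^{-1}f(z^2-\Delta)^{-1}$ on $\mathbb R^d$, evaluated at $(y,x_j)$. In Fourier variables, use $1/(AB)=\int_0^1(\sigma A+(1-\sigma)B)^{-2}d\sigma$ and complete the square. The transform becomes

$$\sum_\xi\hat f(\xi)\int_0^1e^{i\xi\cdot(\sigma x_j+(1-\sigma)y)}\,(z^2+m^2-\Delta)^{-2}(y,x_j)\,d\sigma,\qquad m^2=\sigma(1-\sigma)|\xi|^2 .$$

Put $w=\sqrt{t^2-t_j^2}$. The inverse Laplace transform of the last kernel vanishes for $t<t_j$. For $t>t_j$ it is $J_0(mw)/8\pi$ if $d=3$, and $\sin(mw)/4\pi m$ if $d=2$. Thus, for $t>t_j$,

$$K_j=w^{3-d}\sum_{i\ge0}\ell_{ji}(f)\,w^{2i},\qquad |\ell_{ji}(f)|\le\frac{\Sigma\,\Lambda^{2i}}{(2i)!},\qquad |K_j|\le\Sigma\,w^{3-d},$$

where each $\ell_{ji}$ is a real linear functional.

Set $T=c'\Lambda^{(d-1)/(d+1)}$ and $n=\lceil2\Lambda T\rceil$. Impose $\ell_{ji}(f)=0$ for $i<n$ and $t_j\le T$. Only $CT^d$ arrivals occur by time $T$, so there are at most $C\Lambda T^{d+1}$ conditions. For small $c'$ this is less than the dimension of the space, and some $f\ne0$ satisfies them all.

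For $t\le T$,

$$|K(t)|\le CT^{d+1}\Sigma\sum_{i\ge n}\Big(\frac{e\Lambda T}{2i}\Big)^{2i}\le CT^{d+1}2^{-n}\Sigma .$$

For $t>T$, we have $|K(t)|\le Ct^{d+1}e^{-\gamma t}\Sigma$. Hence $\sup|K|\le Ce^{-cT}\|f\|$, and (10) completes the proof. ∎

## VII. DISCUSSION

The contrast between Corollary 1(a) and Theorem 3 comes from a competition between loss and coverage. In both cavities, loss attenuates the signal exponentially in the recording time. Chaotic rays resolve the scale $1/\Lambda$ after a time of order $\log\Lambda$, so the attenuation costs only a power of $\Lambda$. In a rectangular room, some changes stay hidden for a time that is a power of $\Lambda$, and the signal has decayed by then. Theorem 3 concerns the response itself, so subsequent amplification or windowing cannot recover the signal from beneath a given noise level.

Some receiver positions must be excluded. If a symmetry of the cavity fixes both $x$ and $y$, then any $f$ that is odd under that symmetry has $\mathcal Dp=0$. Membership in $B_T$ can be checked from the baseline arrival times.

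The results have four limitations.

* The constants are not computed, and the pulse must resolve individual arrivals. The theorems are asymptotic and give no numerical prediction for the stairwell of Ref. [1].
* The rays must be uniformly hyperbolic, and the walls must be mirrors of the travel-time metric. Uncoated curved billiards, with grazing rays and diffraction, are not covered.
* The perturbations are smooth changes of the medium. They include weak penetrable objects, but not opaque objects or displaced walls.
* The noise is assumed to be bounded, and the transducers are assumed to stay fixed.

## VIII. CONCLUSION

In a uniformly ray chaotic cavity, one source and one generically placed receiver detect every sufficiently small smooth change of speed, incompressible flow or absorption. The same record images the change, whatever the spatial profile of the loss. The costs are polynomial in the resolution, and the recording time is logarithmic, which is optimal in three dimensions. A lossy rectangular room admits no such guarantee.
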